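\documentclass[a4paper,11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\harm}{\mathcal{H}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}

\title{$L^2$-cohomology of complete K\"ahler metrics\\ with a potential of bounded gradient}
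\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $L^2$-cohomology of a complete K\"ahler metric on a smooth dense Zariski open subset of a projective variety is the intersection cohomology of the variety, provided that the metric dominates the Fubini--Study metric and has a potential of bounded gradient. The singularities and the semisimple coefficient system are arbitrary.
\end{abstract}

\section{Introduction}

Let $M$ be a complete K\"ahler manifold of complex dimension $n$, and let $\harm^k(M)$ be its space of $L^2$ harmonic $k$-forms. If $M$ is Zariski open in a projective variety $X$, one may hope that $\harm^k(M)$ is the intersection cohomology $IH^k(X)$. This is known for a short list of metrics. For Poincar\'e metrics on the complement of a normal crossing divisor it is due to Zucker \cite{Z1}, Cattani--Kaplan--Schmid \cite{CKS} and Kashiwara--Kawai \cite{KK}, and to Mochizuki \cite{Mo2} for coefficients in a harmonic bundle. For a locally symmetric variety and its Baily--Borel compactification it is Zucker's conjecture \cite{Z2}, proved by Looijenga \cite{Lo} and Saper--Stern \cite{SS}. It also holds for the metrics built by Saper \cite{Sa} near isolated singularities, and for those built by Shentu--Zhao \cite{SZ} on any compact complex space. Each of these proofs relies on an explicit model of the metric at infinity, with a local product structure along the strata of $X$.

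Much less is known when there is no such model. Yeganefar treated one case, using Gromov's K\"ahler hyperbolicity \cite{Gro} in place of a model.

\begin{theorem}[\cite{Y}]\label{yeg}
If $M$ is a complete K\"ahler manifold with finite volume and pinched negative sectional curvature, then $\harm^k(M)\simeq H^k(M)$ for $k<n-1$ and $\harm^k(M)\simeq H^k_c(M)$ for $k>n+1$.
\end{theorem}

Here $X$ is obtained by adding one point to each end. The three middle degrees were left as a conjecture in \cite{Y}. They are beyond the direct reach of Gromov's vanishing theorem, and so are most degrees once $X\sm M$ has positive dimension. We show that a hyperbolicity condition of this kind nevertheless determines the $L^2$-cohomology in all degrees, whatever the singularities of $X$.

Let $X\subset\PP^N$ be a reduced projective variety of pure dimension $n\geq1$, let $M$ be a dense Zariski open subset of its regular part, and let $\omega_0$ be the Fubini--Study form.

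\begin{definition}\label{adm}
A K\"ahler metric $\omega$ on $M$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $\omega$ is complete, and $\omega\geq c\,\omega_0$ for some $c>0$;
\item[(b)] $\omega=A\omega_0+\ddb\phi$, where $A$ is a constant and $\phi$ is a smooth real function on $M$ such that $|d\phi|_\omega$ is bounded.
\end{enumerate}
\end{definition}

Nothing is assumed about the curvature of $\omega$, about its growth, or about its behaviour along the strata. As coefficients we take a harmonic bundle $E$ of slow growth (Definition \ref{slow}). This covers the trivial bundle, every polarized variation of Hodge structure with its Hodge metric, and every semisimple local system with its Jost--Zuo metric. Let $\cL(E)$ be the complex of sheaves on $X$ of $E$-valued forms which are locally $L^2$ together with their differential. Our main result is the following.

\begin{theorem}\label{main}
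Let $\omega$ be an admissible metric and $E$ a harmonic bundle of slow growth on $M$. Then the identity of $E$ extends to a unique isomorphism
$$\IC_X(E)\simeq\cL(E)$$
in the derived category of sheaves on $X$. In particular zero is not in the essential spectrum of the Laplacian, and
$$\harm^k(M,E)\simeq IH^k(X,E)\qquad\text{for all }k.$$
\end{theorem}

The conclusion depends only on the quasi-isometry class of $\omega$. Poincar\'e metrics on projective manifolds are admissible up to quasi-isometry, and we will see that locally symmetric metrics are admissible. Unlike a local model, admissibility is inherited by closed subvarieties. We thus obtain a new proof of Zucker's conjecture, and extend it to all smooth subvarieties.

\begin{cor}\label{zucker}
Let $S$ be the quotient of a bounded symmetric domain by a neat arithmetic group. Let $M\subset S$ be a smooth closed algebraic subvariety with the induced metric, and let $X$ be its closure in the Baily--Borel compactification of $S$. Then the conclusion of Theorem \ref{main} holds for every harmonic bundle of slow growth on $M$.
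\end{cor}

Grant Melles and Milman \cite{GMM} extended Saper's metrics to arbitrary singularities, with a view to intersection cohomology. On projective varieties their metrics are, up to quasi-isometry, of the following form.

\begin{cor}\label{saper}
Let $\psi\leq-1$ be a smooth function on $M$ which tends to $-\infty$ along $X\sm M$ and satisfies $\ddb\psi\geq-A_0\omega_0$, with $A_0\geq0$. Then for $A>A_0$ the conclusion of Theorem \ref{main} holds for the metric $A\omega_0-\ddb\log(-\psi)$.
\end{cor}

The simplest case of the theorem, where $X\sm M$ is finite, already gives the formula expected in \cite{Y}.

\begin{cor}\label{neg}
Under the assumptions of Theorem \ref{yeg}, the space $\harm^k(M)$ is isomorphic to $H^k(M)$ for $k<n$, to $\mathrm{Im}(H^n_c(M)\to H^n(M))$ for $k=n$, and to $H^k_c(M)$ for $k>n$.
\end{cor}

We now describe the proof of Theorem \ref{main}. It uses neither the decomposition theorem, nor a purity theorem, nor representation theory. The main difficulty is that $\cL(E)$ is not known to be constructible, so we cannot argue by induction on normal slices. There are three steps.
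\begin{enumerate}
\item[i)] We approximate $\omega$ by metrics $\omega_\nu$ which are standard at infinity, and introduce weights which tend to $1$. For each $\nu$ the weighted forms are easily compared with ordinary cohomology, and Gromov's estimate holds uniformly in $\nu$.
\item[ii)] This uniformity yields a morphism from $\IC_X(E)$ to a complex of bounded sequences of forms. In the limit, $\IC_X(E)$ is a direct summand of $\cL(E)$.
\item[iii)] The class of the diagonal in intersection cohomology then gives an operator $R$ on $L^2$ forms which moves supports very little. We pass to a K\"ahler hyperbolic covering, which has cohomology in degree $n$ only, and show that $R$ acts there as the identity. Pluriharmonic weights localize this statement and show that there is no other summand.
\end{enumerate}
The basic estimate goes back to Donnelly--Fefferman \cite{DF} and Gromov \cite{Gro}. Applying it uniformly to a family of metrics is an idea of Ohsawa \cite{Oh1,Oh2}. Shentu and Zhao \cite{SZ} combined that idea with varying weights to get vanishing theorems with compact supports, and steps i) and ii) owe something to their argument. The use of weights to control supports is due to Andreotti--Vesentini \cite{AV}.

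Section 2 recalls what we need about $L^2$ forms and intersection complexes. Section 3 contains the weighted form of Gromov's estimate and the localization lemma. The covering and the auxiliary metrics are constructed in Section 4. Theorem \ref{main} is proved in Section 5, and the corollaries in Section 6.

\section{$L^2$-cohomology and intersection cohomology}

\subsection{The $L^2$ complex}

Let $Y$ be an oriented Riemannian manifold, and $E$ a flat bundle on $Y$ with a Hermitian metric $h$, which need not be parallel. We also write $E$ for the local system of flat sections. We denote by $d$ the differential on $E$-valued forms and by $\delta$ its formal adjoint. Let $D(Y,E)$ be the complex of $L^2$ forms $u$ such that the distribution $du$ is $L^2$.

Suppose that $Y$ is complete. Then smooth compactly supported forms are dense for the graph norm of $d$, and also for the joint graph norm of $d$ and $\delta$ \cite{AV}. This gives the Stokes formula
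\begin{equation}\label{stokes}
\int_Y d(v\wedge u)=0,\qquad u\in D(Y,E),\quad v\in D(Y,E^*).
\end{equation}
The space of closed $L^2$ forms is the orthogonal sum of $\harm(Y,E)=\ker d\cap\ker\delta$ and of the closure of $dD(Y,E)$. If $D(Y,E)$ has finite dimensional cohomology, then $d$ has closed range. In that case the cohomology is $\harm(Y,E)$, and zero is not in the essential spectrum.

Now let $X$, $M$, $\omega$ be as in the introduction. For $W$ open in $X$, a section of $\cL(E)$ over $W$ is a form $u$ on $W\cap M$ such that $u$ and $du$ are $L^2$ on $K\cap M$ for every compact $K\subset W$. By a smooth function on $X$ we mean the restriction of a smooth function on the ambient manifold. Such a function has bounded gradient, since $\omega\geq c\,\omega_0$. Hence $\cL(E)$ is a complex of fine sheaves. It resolves $E$ over $M$, and its complex of global sections is $D(M,E)$. The second assertion of Theorem \ref{main} therefore follows from the first.

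\subsection{Harmonic bundles}

On a complex manifold, write the flat connection of $(E,h)$ as $\nabla^u+\Psi$, with $\nabla^u$ unitary and $\Psi$ self-adjoint. Put
$$d''=(\nabla^u)^{0,1}+\Psi^{1,0},\qquad d'=(\nabla^u)^{1,0}+\Psi^{0,1},\qquad d^c=d''-d'.$$
On a K\"ahler manifold, let $L$ be the product with the K\"ahler form and $\Lambda$ its adjoint. For every metric $h$ one has the identities \cite[\S\S1--2]{Si}
\begin{equation}\label{kid}
\delta=i[\Lambda,d^c],\qquad (d^c)^*=-i[\Lambda,d].
\end{equation}
One says that $(E,h)$ is a harmonic bundle if $(d'')^2=0$. In this case $dd^c+d^cd=0$. Duals and holomorphic pull-backs of harmonic bundles are harmonic.

\begin{definition}\label{slow}
The bundle $(E,h)$ on $M$ has \emph{slow growth} if $M$ has a smooth projective compactification with normal crossing boundary, locally $\{z_1\cdots z_l=0\}$, with the following property. Near each boundary point, every multivalued flat section $e$ of $E$ or $E^*$ satisfies
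$$|e|\leq C_\epsilon|z_1\cdots z_l|^{-\epsilon}\qquad\text{for all }\epsilon>0$$
on each region where the arguments of $z_1,\ldots,z_l$ are bounded.
\end{definition}

The condition is preserved under pull-back by morphisms of normal crossing pairs, because the $z_i$ pull back to monomials times units. It holds for a polarized complex variation of Hodge structure, because $\Psi$ is then bounded for the Poincar\'e metric. More generally, every semisimple local system on $M$ carries a harmonic metric of slow growth, namely the tame pure imaginary metric of Jost--Zuo and Mochizuki \cite{JZ,Mo1}. These facts serve only to provide examples.

\subsection{Intersection complexes}

We refer to \cite{GM,BBD,KS} for what follows. We normalize $\IC(E)=\IC_X(E)$ so that its restriction to $M$ is $E$ in degree $0$. It does not change when $M$ is replaced by a smaller dense Zariski open set, and its endomorphisms are those of $E$. The Verdier dual of $\IC(E^*)$ is $\IC(E)[2n]$. For an algebraic Whitney stratification with open part $M$, and a stratum $S\subset X\sm M$ of complex codimension $c$, the cohomology sheaves satisfy
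\begin{equation}\label{supp}
H^k(\IC(E))|_S=0\qquad\text{for }k\geq c.
\end{equation}
This condition and the dual one characterize $\IC(E)$ among the extensions of $E$. In particular, Theorem \ref{main} can be checked locally on $X$.

Let $\Delta\subset X\times X$ be the diagonal. By duality \cite[Proposition 3.4.4]{KS}, the identity of $\IC(E)$ corresponds to a class
\begin{equation}\label{diag}
[\Delta]\in H^{2n}_\Delta\big(X\times X,\IC(E)\boxtimes\IC(E^*)\big).
\end{equation}
Over $M\times M$ it is the Thom class of the diagonal, tensored with the identity of $E$.

\begin{lemma}\label{split}
Suppose that $\IC(E)\to\cL(E)$ and $\IC(E^*)\to\cL(E^*)$ are morphisms which restrict to the natural ones on a dense Zariski open set. Then the first has a left inverse.
\end{lemma}

\begin{proof}
Since $\cL(E^*)$ is fine, its Verdier dual is $W\mapsto\Hom(\Gamma_c(W,\cL(E^*)),\mathbb C)$. By (\ref{stokes}), integration maps $\cL(E)[2n]$ to this complex. Composing with the dual of the second morphism, we get $\cL(E)\to\IC(E)$. The resulting endomorphism of $\IC(E)$ is invertible on a dense Zariski open set, by Poincar\'e duality. Hence it is invertible.
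\end{proof}

The next lemma is familiar for constructible complexes (compare \cite[\S10.3]{KS}). We need it without that assumption.

\begin{lemma}\label{stein}
Let $X$ be a stratified subvariety of pure dimension $n$ of a projective manifold $\Pi$, and $\cQ$ a bounded complex of fine sheaves on $X$. Assume that $H^k_c(X\cap W,\cQ)=0$ for $k<n$ and for every Stein open set $W\subset\Pi$ of small diameter. Let $\cK$ be a bounded complex with $H^k(\cK)|_S=0$ for every stratum $S$ and every $k>n-\dim S$. Then $\Hom(\cK,\cQ[-1])=0$.
\end{lemma}

\begin{proof}
Let $i:S\to X$ be a stratum of dimension $s$. Take a small chart of $\Pi$ in which $S=\mathbb C^s\times\{0\}$. Consider sets $T=T_1\times\cdots\times T_s\times\{0\}$, where each $T_l$ is a closed disc, a circle or an open disc. We claim that if $r$ of the factors are open discs, then
$$H^k_T(X,\cQ)=0\qquad\text{for }k<n-r.$$

If $r=0$, then $T$ is compact and has a basis of Stein neighbourhoods $W_1\Supset W_2\Supset\cdots$. The complex $\Gamma(X\sm T,\cQ)$ is the inverse limit of the surjective system $\Gamma(X\sm W_m,\cQ)$. Hence there is an exact sequence
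$$0\to{\varprojlim}^1H_c^{k-1}(X\cap W_m,\cQ)\to H^k_T(X,\cQ)\to\varprojlim H^k_c(X\cap W_m,\cQ)\to0,$$
which proves the claim. If $r>0$, replace one open disc by its closure to get $T'$, and by its boundary to get $T''$. The claim then follows by induction from the exact sequence $H^k_{T'}\to H^k_T\to H^{k+1}_{T''}$.

Taking $r=s$, we see that $i^!\cQ$ has cohomology only in degrees $\geq n-s$. Therefore
$$\Hom(i_!i^*\cK,\cQ[-1])=\Hom(i^*\cK,i^!\cQ[-1])=0.$$
This suffices, since $\cK$ is a finite successive extension of the complexes $i_!i^*\cK$.
\end{proof}

\section{K\"ahler hyperbolicity with weights}

\subsection{Gromov's estimate}

The following is the argument of \cite[Theorem 1.4.A]{Gro}, with coefficients and with a weight. The useful point is that only the Levi form of the weight matters, and not its gradient.

\begin{prop}\label{gromov}
Let $(Y,\omega)$ be a complete K\"ahler manifold of dimension $n$, with $\omega=d\theta$ and $|\theta|\leq\Theta$. There are constants $\lambda,C>0$, depending only on $n$ and $\Theta$, with the following property. Let $E$ be a harmonic bundle, and $\psi$ a smooth real function with $|\ddb\psi|\leq\lambda$. Let $u$ be a closed $k$-form with $e^\psi u\in L^2$. If $k=n$, assume also that $u=dw_0$ with $e^\psi w_0\in L^2$. Then
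$$u=dw\qquad\text{with}\qquad\|e^\psi w\|\leq C\|e^\psi u\|.$$
\end{prop}

\begin{proof}
Give $E$ the metric $e^{2\psi}h$, and use it for all norms and adjoints. This changes $\nabla^u$ into $\nabla^u+d\psi$ and $\Psi$ into $\Psi-d\psi$, so it adds $2(\db\psi-\partial\psi)\wedge$ to $d^c$. For the new operator $d^c$ we thus have $dd^c+d^cd=4\,\partial\db\psi\wedge$. By (\ref{kid}) and the Jacobi identity, the Laplacians of $d$ and $d^c$ differ by $i[\Lambda,dd^c+d^cd]$. Hence for $v\in C_0^\infty$,
$$\|d^cv\|^2\leq\|dv\|^2+\|\delta v\|^2+C\lambda\|v\|^2.$$

Let $v$ have degree $<n$, so that $|v|\leq|Lv|$. We have $Lv=d(\theta\wedge v)+\theta\wedge dv$, and (\ref{kid}) gives $\delta Lv=L\delta v-id^cv$. Therefore
\begin{align*}
\|v\|^2\leq\|Lv\|^2&=\langle\theta\wedge v,\delta Lv\rangle+\langle\theta\wedge dv,Lv\rangle\\
&\leq C\|v\|\big(\|dv\|+\|\delta v\|+\sqrt\lambda\,\|v\|\big).
\end{align*}
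For $\lambda$ small we obtain
\begin{equation}\label{gap}
\|v\|\leq C(\|dv\|+\|\delta v\|).
\end{equation}
Applying this to $E^*$ and $-\psi$, and using the Hodge star, we get (\ref{gap}) in degrees $>n$ as well. By completeness, it holds in degrees $\neq n$ whenever $v$, $dv$ and $\delta v$ are $L^2$.

Let $k\neq n$ and $v\in C_0^\infty$, and let $v'$ be the orthogonal projection of $v$ on $\ker d$. Then $\delta v'=\delta v$, so $|\langle u,v\rangle|=|\langle u,v'\rangle|\leq C\|u\|\|\delta v\|$. The Hahn--Banach theorem now provides $w$. If $k=n$, let $w$ be the projection of $w_0$ on $(\ker d)^\perp$. Then $dw=u$ and $\delta w=0$, and (\ref{gap}) applies to $w$.
\end{proof}

\subsection{Control of supports}

Proposition \ref{gromov} is uniform over all pluriharmonic weights. We now turn this uniformity into information on supports, by a Mittag-Leffler argument.

Let $Y$ be a Riemannian manifold with a flat Hermitian bundle $E$. Let $x_1,\ldots,x_m$ be smooth real functions on $Y$ with $|x_l|\leq1$ and $|dx_l|\leq A$. For $\xi\in\mathbb N^m$ put
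$$|\xi|=\sum\xi_l,\qquad\|u\|_\xi=\|e^{\sum\xi_lx_l}u\|.$$
Fix an integer $p$. Let $\cZ$ consist of the closed $L^2$ forms of degree $<p$, together with the elements of $dD(Y,E)$ of degree $p$.

\begin{lemma}\label{cut}
Let $T$ be an endomorphism of the complex $D(Y,E)$, and let $\epsilon>0$. Assume that for every $\xi\in\mathbb N^m$:
\begin{enumerate}
\item $\|Tu\|_\xi\leq Ae^{\epsilon|\xi|}\|u\|_\xi$ for all $u$;
\item for each $u\in\cZ$ there is $w$ with $dw=Tu$ and $\|w\|_\xi\leq Ae^{\epsilon|\xi|}\|u\|_\xi$.
\end{enumerate}
If $u\in\cZ$ is supported in $\bigcap_l\{x_l\leq a_l\}$, then $T^{2^m}u=dw$, where $w$ is supported in $\bigcap_l\{x_l\leq a_l+4^m\epsilon\}$ and $\|w\|\leq C\|u\|$. The constant $C$ depends only on $m$, $A$ and $\epsilon$.
\end{lemma}

\begin{proof}
Put $T_r=T^{2^r}$ and $\epsilon_r=4^r\epsilon$, so that $\|T_ru\|_\xi\leq Ce^{\epsilon_r|\xi|}\|u\|_\xi$. Letting $\xi_l\to\infty$, we see that if $u$ is supported in $\{x_l\leq a\}$, then $T_ru$ is supported in $\{x_l\leq a+\epsilon_r\}$. We prove the following statement by induction on $r$; the lemma is the case $r=m$, $\xi=0$.
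\begin{quote}
If $u\in\cZ$ is supported in $\bigcap_{l\leq r}\{x_l\leq a_l\}$, then for each $\xi$ there is $w$, supported in $\bigcap_{l\leq r}\{x_l\leq a_l+\epsilon_r\}$, with $dw=T_ru$ and $\|w\|_\xi\leq Ce^{\epsilon_r|\xi|}\|u\|_\xi$.
\end{quote}
For $r=0$ this is the second assumption. Suppose it holds for $r$. Write $x=x_{r+1}$ and $a=a_{r+1}$, and let $u$ be supported also in $\{x\leq a\}$.

Fix $\xi$, and let $\xi(k)$ be obtained by adding $k$ to $\xi_{r+1}$. Then $\|u\|_{\xi(k)}\leq e^{ka}\|u\|_\xi$. The induction hypothesis gives forms $w_k$ with
\begin{equation}\label{wk}
dw_k=T_ru,\qquad\|w_k\|_{\xi(k)}\leq Ce^{\epsilon_r(|\xi|+k)+ka}\|u\|_\xi.
\end{equation}
The norms with indices $\xi(k)$ and $\xi(k+1)$ differ by a factor at most $e$. The form $w_{k+1}-w_k$ is closed of degree $<p$, so it lies in $\cZ$. A second application of the induction hypothesis gives $z_k$, supported in $\bigcap_{l\leq r}\{x_l\leq a_l+2\epsilon_r\}$, with
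$$dz_k=T_r(w_{k+1}-w_k),\qquad\|z_k\|_{\xi(k)}+\|dz_k\|_{\xi(k)}\leq Ce^{2\epsilon_r(|\xi|+k)+ka}\|u\|_\xi.$$

Let $\chi$ be a cut-off function of $x$, equal to $0$ for $x\leq a+3\epsilon_r$ and to $1$ for $x\geq a+4\epsilon_r$. Then
$$\|\chi z_k\|_\xi+\|d(\chi z_k)\|_\xi\leq Ce^{-k\epsilon_r}e^{2\epsilon_r|\xi|}\|u\|_\xi.$$
So we may define
$$w=T_rw_0+\sum_{k\geq0}d(\chi z_k).$$
It satisfies $dw=T_r^2u=T_{r+1}u$, the required estimate, and the support conditions for $l\leq r$. On $\{x>a+4\epsilon_r\}$ the partial sums are equal to $T_rw_k$. By (\ref{wk}), their $\xi$-norm on this set is $O(e^{-2k\epsilon_r})$. Hence $w$ vanishes there.
\end{proof}

\section{Auxiliary metrics}

\subsection{A hyperbolic ambient space}

Let $C_0$ be a curve of genus $2$, and put $\Pi=C_0^N$. The maps $C_0^N\to(\PP^1)^N\to\mathrm{Sym}^N\PP^1=\PP^N$ define a finite surjective morphism $q:\Pi\to\PP^N$. The class of $q^*\omega_0$ contains a multiple $\omega_\Pi$ of the product of the hyperbolic metrics. Thus $q^*\omega_0=\omega_\Pi+\ddb f$, with $f$ smooth on $\Pi$.

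Fix $x\in X$, and compose $q$ with a general automorphism of $\PP^N$. Then $q$ is unramified over $x$, and $M'=q^{-1}(M)$ is smooth by Kleiman's transversality theorem \cite{Kl}. Since $q$ is open, $M'$ is dense in $X'=q^{-1}(X)$. The metric
$$\omega'=q^*\omega+\omega_\Pi=(A+1)\omega_\Pi+\ddb(q^*\phi+Af)$$
satisfies Definition \ref{adm} on $M'$, with $\omega_\Pi$ in place of $\omega_0$. Near a point above $x$, the map $q$ is biholomorphic and $\omega'$ is quasi-isometric to $q^*\omega$. Finally, $q^*E$ is harmonic of slow growth. As Theorem \ref{main} is local on $X$, it is enough to prove it for $(X',M',\omega',q^*E)$.

\emph{Until the end of Section 5, we therefore assume that $X\subset\Pi$, and $\omega_0$ denotes $\omega_\Pi$.} Adding a multiple of $\omega_0$ to $\omega$, we may also assume that $A>0$. Write $\Pi=\Gamma\backslash\DD^N$, where $\DD$ is the unit disc. A hat will denote the preimage in $\DD^N$. On $\DD^N$ the form $\omega_0$ is the differential of a bounded form. Hence the same is true of $\omega$ on $\widehat M$.

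\subsection{Approximation of the metric}

Choose a section $s$ of an ample Hermitian line bundle on $\Pi$ which vanishes on $X\sm M$, but on no component of $X$. Put
$$U=X\sm\{s=0\}\subset M,\qquad\rho=-\log|s|,$$
and let $j:U\to X$ be the inclusion. We scale $s$ so that $\rho\geq1$. The form $\ddb\rho$ is bounded with respect to $\omega_0$.

By Hironaka's theorems, there is a sequence of blow-ups $\pi:\widetilde X\to X$, with centres outside $U$, such that $\widetilde X$ is smooth and $\widetilde X\sm U=\bigcup D_i$ is a simple normal crossing divisor. We may require that $\widetilde X$ dominates the compactification in Definition \ref{slow}. Let $g_c$ be a cylindrical metric on $U$, that is, one locally quasi-isometric to
$$\sum_{i\leq l}|dz_i/z_i|^2+\sum_{i>l}|dz_i|^2.$$
We first need a reference metric of Saper type.

\begin{lemma}\label{eta}
There are a constant $A'>0$ and a smooth function $\sigma$ on $U$, tending to $-\infty$ along $X\sm U$, such that $\eta=A'\omega_0+\ddb\sigma$ satisfies
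$$\eta\geq\omega_0+i\partial\sigma\wedge\db\sigma,\qquad C^{-1}\rho^{-3}g_c\leq\eta\leq Cg_c.$$
In particular $\eta$ is complete.
\end{lemma}

\begin{proof}
Since $\pi$ is a sequence of blow-ups, there is an effective divisor $F$ supported in $\bigcup D_i$ such that $-F$ is $\pi$-ample. After adding the divisor of $\pi^*s$, its support is all of $\bigcup D_i$. Let $s_F$ and $s_i$ be the canonical sections of $\mathcal O(F)$ and $\mathcal O(D_i)$. For a suitable metric on $\mathcal O(F)$ and for $A_1$ large, $A_1\omega_0+\ddb\log|s_F|^2$ extends to a K\"ahler form on $\widetilde X$. Scale the metrics so that $|s_F|^2$ and the $|s_i|^2$ are at most $1/e$, and put
$$\tau=-\log|s_F|^2+\epsilon\sum_i\log(-\log|s_i|^2)\geq1.$$
For $\epsilon$ small, $\omega_P=A_1\omega_0-\ddb\tau$ is the usual Poincar\'e metric. Thus $C^{-1}\rho^{-2}g_c\leq\omega_P\leq Cg_c$. Moreover $\tau$ is comparable to $\rho$, and $d\tau$ is bounded for $g_c$. With $\sigma=-\log\tau$ and $A'=A_1+1$ we get
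$$\eta=(A_1+1-A_1/\tau)\,\omega_0+\omega_P/\tau+i\partial\sigma\wedge\db\sigma,$$
and the inequalities follow. The metric $\eta$ is complete because $\sigma$ is proper and has bounded gradient.
\end{proof}

\begin{lemma}\label{approx}
There are complete K\"ahler metrics $\omega_\nu=A_\nu\omega_0+\ddb\phi_\nu$ on $U$, for $\nu=1,2,\ldots$, such that
\begin{enumerate}
\item $\omega_\nu\geq c\,\omega_0$, $|A_\nu|\leq C$ and $|d\phi_\nu|_{\omega_\nu}\leq C$, with $c,C>0$ independent of $\nu$;
\item $\omega_\nu\to\omega$ uniformly on compact subsets of $U$;
\item each $\omega_\nu$ is quasi-isometric to $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\phi$ is bounded above. Let $V$ be a small ball in $\widetilde X$, and $f_0$ the pull-back of a local potential of $\omega_0$. The function $\Phi=\phi+Af_0$ on $V\cap U$ satisfies $\ddb\Phi=\omega\geq a\,i\partial\Phi\wedge\db\Phi$ for some $a>0$. So $-e^{-a\Phi}$ is plurisubharmonic and negative, and it extends to a plurisubharmonic function on $V$. The extension is strictly negative by the maximum principle. Being upper semicontinuous, it is locally bounded above by a negative constant. Hence $\Phi$ is locally bounded above, and so is $\phi$.

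Let $\mu(t_1,t_2)$ be a regularized maximum. It is smooth, convex and nondecreasing, satisfies $\partial_1\mu+\partial_2\mu=1$, and equals $\max(t_1,t_2)$ when $|t_1-t_2|\geq1$. Put
$$\phi_\nu=\mu\big(\phi+2\sigma/\nu,\ \sigma/\nu-C_\nu\big),\qquad A_\nu=A+2A'/\nu.$$
We choose $C_\nu$ so large that $\phi_\nu=\phi+2\sigma/\nu$ near $\{\rho\leq\nu\}$. On that set $\omega_\nu=\omega+2\eta/\nu$, which gives the second property.

Let $t\in[0,1]$ be the value of $\partial_1\mu$ at a point. By convexity of $\mu$,
$$\omega_\nu\geq t\omega+(1-t)A\omega_0+\eta/\nu,\qquad d\phi_\nu=t\,d\phi+(1+t)\,d\sigma/\nu.$$
So $\omega_\nu$ is a complete K\"ahler metric which dominates a fixed multiple of $\omega_0$. We also get $|t\,d\phi|^2_{\omega_\nu}\leq|d\phi|^2_\omega$ and $|d\sigma/\nu|^2_{\omega_\nu}\leq|d\sigma|^2_\eta$. This proves the first property.

Finally, $\phi+\sigma/\nu$ tends to $-\infty$ along $X\sm U$. Outside a compact subset of $U$ we therefore have $\omega_\nu=(A+A'/\nu)\omega_0+\eta/\nu$. This gives the third property.
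\end{proof}

\subsection{Exponential weights}

For the metric $\eta$, an exponential weight reduces $L^2$-cohomology to ordinary cohomology. Let $\cT(E)$ be the complex of sheaves on $X$ of forms $u$ on $U$ such that, for every $\epsilon>0$, the forms $e^{-\epsilon\rho}u$ and $e^{-\epsilon\rho}du$ are $L^2$ for $\eta$, locally on $X$.

\begin{lemma}\label{crude}
\begin{enumerate}
\item $\cT(E)\simeq Rj_*E$.
\item Let $\beta>0$, and let $u$ be a closed form on $\widehat U$ with $e^{2\beta\rho}u\in L^2(\eta)$. Then there is a form $w$, with $e^{\beta\rho}w$ and $e^{\beta\rho}dw$ in $L^2(\eta)$, such that $u-dw$ is supported over a compact subset of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a small polydisc of $\widetilde X$ centred on $\bigcup D_i$, and put $y_i=-\log|z_i|$ for $i\leq l$. Its intersection with $U$ is a product $(y_0,\infty)^l\times\Sigma$. There $\rho=\sum m_iy_i+O(1)$, with all $m_i>0$. Let $h_0$ be a metric on $E$ which is parallel in the directions $y_i$. By Lemma \ref{eta} and slow growth, the pointwise norms and volume forms of $(\eta,h)$ and $(g_c,h_0)$ differ by factors at most $C_\epsilon e^{\epsilon\rho}$, for every $\epsilon>0$.

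1. Define $\cT(E)$ on $\widetilde X$ by the same conditions. By the above, we may use the product metrics $(g_c,h_0)$ and the weights $e^{-\epsilon\sum m_iy_i}$. In particular these sheaves are fine. Let $\chi\in C_0^\infty(y_0,\infty)$ have integral $1$, and set
$$Hu=\int\chi(t)\Big(\int_t^{y_1}i_{\partial/\partial y_1}u\Big)dt,\qquad Pu=\int\chi(t)\,u|_{y_1=t}\,dt.$$
Then $dH+Hd=1-P$. By Hardy's inequality, $H$ and $P$ are bounded for each of our weights. Doing this for $y_1,\ldots,y_l$ in turn retracts the sections of $\cT(E)$ over the polydisc onto the $L^2_{loc}$ de Rham complex of $\Sigma$. The same operators retract the complex of all $L^2_{loc}$ forms on the product. So the inclusion of $\cT(E)$ in the direct image of the $L^2_{loc}$ de Rham complex of $U$ is a quasi-isomorphism of fine complexes on $\widetilde X$. It remains one after applying $\pi_*$.

2. Consider the following fine complex on $\widetilde X$. A section over $W$ is a form $v$ on the preimage of $W\cap U$ in $\widehat U$ such that, locally on $W$, both $e^{b\rho}v$ and $e^{b\rho}dv$ are $L^2$ on the full preimage, for some $b>\beta$. Again we may compute with $(g_c,h_0)$. The operator $Hv=-\int_{y_1}^\infty i_{\partial/\partial y_1}v$, applied on each sheet, is bounded for the weights $e^{b\sum m_iy_i}$ and satisfies $dH+Hd=1$. Thus the restriction of our complex to $\bigcup D_i$ is exact, and so is the complex of its global sections there. This means that $u=dw'$ over a neighbourhood of $\bigcup D_i$. We take for $w$ the product of $w'$ with a cut-off function on $\widetilde X$.
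\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{A morphism from the intersection complex}

Let $\cL_\nu(E)$ be the $L^2$ complex of sheaves on $X$ defined by forms on $U$ and by the norm $\|e^{-\rho/\nu}u\|_{\omega_\nu}$. Put $\cP(E)=\prod_\nu\cL_\nu(E)$. Let $\cB(E)\subset\cP(E)$ be the subcomplex of sequences $(u_\nu)$ such that the norms of $u_\nu$ and $du_\nu$ are bounded independently of $\nu$, locally on $X$. Since $\omega_\nu\geq c\,\omega_0$, the complexes $\cP(E)$, $\cB(E)$ and $\cQ=\cP(E)/\cB(E)$ consist of modules over the smooth functions on $X$. So they are fine. Constant sequences define morphisms $j_!E\to\cB(E)$ and $\cT(E)\to\cP(E)$.

The set $M\sm U$ is a complex hypersurface of $M$. As is well known, there are smooth functions $\chi_k:M\to[0,1]$ such that
\begin{equation}\label{cap}
\chi_k=0\text{ near }M\sm U,\qquad\chi_k\to1\text{ on }U,\qquad d\chi_k\to0\text{ in }L^2_{loc}(M).
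\end{equation}

Fix a nonprincipal ultrafilter on the integers $\nu$, and let $(u_\nu)$ be a section of $\cB(E)$ over $W$. Along the ultrafilter, $u_\nu$ and $du_\nu$ have weak limits $u$ and $u'$ in $L^2_{loc}(W\cap U)$. By Lemma \ref{approx} and lower semicontinuity of the norm, $u$ and $u'$ are $L^2$ for $\omega$ over compact subsets of $W$. The equation $du=u'$ holds on $W\cap U$. Multiplying test forms by $\chi_k$, we see that it holds on $W\cap M$. We have thus defined a morphism of complexes
$$\lim:\cB(E)\to\cL(E).$$

\begin{prop}\label{morph}
In the derived category, $j_!E\to\cB(E)$ factors through $j_!E\to\IC(E)$.
\end{prop}

\begin{proof}
We first show that $\cQ$ satisfies the assumption of Lemma \ref{stein}. Let $W\subset\Pi$ be a Stein open set, small enough to lift to $\DD^N$, and let $k<n$. A class in $H^k_c(X\cap W,\cQ)$ is represented by a section $(v_\nu)$ of $\cP(E)$, supported in a compact set $K\subset W$, such that $(dv_\nu)$ is bounded.

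Since $W$ is Stein, there are holomorphic functions $g_1,\ldots,g_r$ on $W$ and a union $W'$ of components of $\{\max|g_l|<1\}$ with $K\subset W'\Subset W$. Replacing the $g_l$ by powers, we may assume that $|g_l|\leq1/4$ on $K$. On $Y=W'\cap U$ consider
$$\omega_\nu'=\omega_\nu+\sum_lg_l^*\omega_{\DD},$$
where $\omega_{\DD}$ is the hyperbolic metric of the disc. These metrics are complete. By Lemma \ref{approx}, they are differentials of uniformly bounded forms. Let $x_1,\ldots,x_m$ be the functions $\pm\mathrm{Re}\,g_l$ and $\pm\mathrm{Im}\,g_l$. The set $K'=X\cap W'\cap\bigcap\{x_l\leq1/2\}$ is compact, and $\omega'_\nu$ and $\omega_\nu$ are uniformly equivalent on it.

The $x_l$ are pluriharmonic. Hence there is $\nu_0$ such that Proposition \ref{gromov} applies to $(Y,\omega'_\nu)$ and to the weight $-\rho/\nu+\sum\xi_lx_l$, for all $\nu\geq\nu_0$ and all $\xi$. So Lemma \ref{cut} applies to the metric $e^{-2\rho/\nu}h$, with $T=1$, $p=n$ and $4^m\epsilon=1/8$, and with constants independent of $\nu$.

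Applied to $dv_\nu$, the lemma gives a bounded sequence $(v'_\nu)$, supported in $\bigcap\{x_l\leq3/8\}$, with $dv'_\nu=dv_\nu$. Applied to the closed $k$-form $v_\nu-v'_\nu$, it gives $v_\nu-v'_\nu=dw_\nu$ with $w_\nu$ supported in $K'$. The finitely many indices $\nu<\nu_0$ do not matter in $\cQ$. Hence our class is zero.

Now stratify $X$ with open part $U$, let $i:X\sm U\to X$ be the inclusion, and consider the triangle
$$\cK\to j_!E\to\IC(E)\to\cK[1],\qquad\cK=i_*i^*\IC(E)[-1].$$
By (\ref{supp}) and Lemma \ref{stein}, we have $\Hom(\cK,\cQ[-1])=0$. So the map $\Hom(\cK,\cB(E))\to\Hom(\cK,\cP(E))$ is injective. The composite $\cK\to j_!E\to\cP(E)$ factors through $\cT(E)\simeq Rj_*E$, and it therefore vanishes because $j^*\cK=0$. Hence $\cK\to j_!E\to\cB(E)$ is zero, which proves the proposition.
\end{proof}

We fix such factorizations for $E$ and for $E^*$. Composing with $\lim$, we obtain
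$$\iota:\IC(E)\to\cL(E),$$
and likewise for $E^*$. By Lemma \ref{split}, $\iota$ has a left inverse.

\subsection{The operator defined by the diagonal}

From now on $x_1,\ldots,x_m$, with $m=4N$, denote the functions $\pm\mathrm{Re}\,z_i$ and $\pm\mathrm{Im}\,z_i$ on $\DD^N$. Let $\epsilon>0$. Choose $r>0$, much smaller than the injectivity radius of $\Pi$, such that the $\omega_0$-balls of radius $3r$ in $\DD^N$ have Euclidean diameter at most $\epsilon$. Let $\cN\subset X\times X$ be the set of pairs at distance $<r$ in $\Pi$.

The class (\ref{diag}) has an image in $H^{2n}_c(\cN,\cB(E)\boxtimes\cB(E^*))$, where the tensor product is the algebraic one. This complex is fine, because products of partitions of unity on the two factors give arbitrarily fine partitions of unity on $X\times X$. So the image is represented by a closed section $\kappa$ with compact support in $\cN$. Using such a partition of unity, we write it as a finite sum
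$$\kappa=\sum_i(a_{i,\nu})_\nu\boxtimes(b_{i,\nu})_\nu.$$
Here the two factors are homogeneous global sections of $\cB(E)$ and $\cB(E^*)$, and for each $i$ they are supported in a common ball of radius $3r$. Let $a_i$ and $b_i$ be their images under $\lim$. The forms $\kappa_\nu=\sum a_{i,\nu}\boxtimes b_{i,\nu}$ and $\sum a_i\boxtimes b_i$ are closed.

Lift each of these balls to $\DD^N$, together with the forms it carries. For a form $u$ on $\widehat U$ or $\widehat M$, put
$$R_\nu u=\sum_{i,\ \gamma\in\Gamma}\pm\Big(\int\gamma^*b_{i,\nu}\wedge u\Big)\gamma^*a_{i,\nu},\qquad Ru=\sum_{i,\ \gamma\in\Gamma}\pm\Big(\int\gamma^*b_i\wedge u\Big)\gamma^*a_i.$$
The signs are those of integration along the second factor, with the convention for which the diagonal gives the identity. The translates of the balls have bounded overlap. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{Rbound}
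\|e^{-\rho/\nu}R_\nu u\|_{\omega_\nu}\leq C\|e^{\rho/\nu}u\|_{\omega_\nu},\qquad\|Ru\|_\xi\leq Ce^{\epsilon|\xi|}\|u\|_\xi,
\end{equation}
with $C$ independent of $\nu$ and $\xi$. The norms $\|\cdot\|_\xi$ are taken for $\omega$. The kernels are closed, so by (\ref{stokes}) the operators $R_\nu$ and $R$ commute with $d$ on the corresponding $L^2$ complexes.

\begin{prop}\label{identity}
For every closed form $u\in D(\widehat M,E)$, we have $u-Ru\in dD(\widehat M,E)$.
\end{prop}

\begin{proof}
By Proposition \ref{gromov} we may assume that $u$ has degree $n$. For $n$-forms $u$ and $v$ with values in $E$ and $E^*$, put
$$I_\nu(v,u)=\int_{\widehat U}v\wedge(u-R_\nu u),\qquad I(v,u)=\int_{\widehat M}v\wedge(u-Ru).$$
Write $\|u\|_{(\nu)}=\|e^{2\rho/\nu}u\|_{\omega_\nu}$. By (\ref{Rbound}), we have $|I_\nu(v,u)|\leq C\|v\|_{(\nu)}\|u\|_{(\nu)}$.

\emph{First step: $I_\nu(v,u)=0$ if $u$ and $v$ are closed and of finite norm $\|\cdot\|_{(\nu)}$.} By (\ref{stokes}) and (\ref{Rbound}), $I_\nu(v,u)$ does not change if we add to $u$ or $v$ a form $dw$ with $e^{\rho/\nu}w$ and $e^{\rho/\nu}dw$ in $L^2(\omega_\nu)$. By Lemma \ref{crude}, we may thus assume that $u$ and $v$ are supported over a compact set $K\subset U$. Next apply de Rham's regularization in finitely many charts of $U$, lifted to $\widehat U$. After enlarging $K$, we may then assume that $u$ and $v$ are smooth, with all derivatives in $L^2$.

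The sum $\sum_\gamma\gamma^*v\boxtimes\gamma^*u$ now converges in the $C^\infty$ topology. Its restriction to the pairs at distance $<r$ descends to a smooth closed form $\Xi$ on $\cN\cap(U\times U)$, which vanishes outside $K\times K$. The pairing of $\Xi$ with $\kappa_\nu$ is $\int v\wedge R_\nu u$, and its integral over the diagonal is $\int v\wedge u$. Over $U$, the morphisms $\IC(E)\to\cL_\nu(E)$ and $\IC(E^*)\to\cL_\nu(E^*)$ are the natural ones. So on $U\times U$ the form $\kappa_\nu$ is cohomologous to the current of integration on the diagonal, with supports contained in a compact subset of $\cN$. The two integrals are therefore equal.

\emph{Second step: passage to the limit.} Let $u$ and $v$ be smooth $n$-forms with compact support in $\widehat U$, not necessarily closed. For $\nu$ large, Proposition \ref{gromov} applies to $(\widehat U,\omega_\nu)$ and the weight $2\rho/\nu$, with a uniform constant. It gives $u_\nu$ with $du_\nu=du$ and $\|u_\nu\|_{(\nu)}\leq C\|du\|_{(\nu)}$, and similarly $v_\nu$. By the first step, $I_\nu(v-v_\nu,u-u_\nu)=0$. Hence
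$$|I_\nu(v,u)|\leq C\big(\|dv\|_{(\nu)}\|u\|_{(\nu)}+\|v\|_{(\nu)}\|du\|_{(\nu)}+\|dv\|_{(\nu)}\|du\|_{(\nu)}\big).$$
Only finitely many $\gamma$ contribute to $I_\nu(v,u)$, so this number tends to $I(v,u)$ along the ultrafilter. By Lemma \ref{approx} we obtain, for the metric $\omega$,
$$|I(v,u)|\leq C\big(\|dv\|\|u\|+\|v\|\|du\|+\|dv\|\|du\|\big).$$
By completeness of $\omega$ and (\ref{cap}), smooth forms with compact support in $\widehat U$ are dense in $D(\widehat M,E)$ and $D(\widehat M,E^*)$. So this inequality holds on these spaces. In particular $I(v,u)=0$ for all closed $L^2$ forms $u$ and $v$ on $\widehat M$.

Taking for $v$ the Hodge star of an element of $\harm^n(\widehat M,E)$, we see that the closed form $u-Ru$ is orthogonal to all harmonic forms. It therefore lies in the closure of $dD(\widehat M,E)$. This space is closed by Proposition \ref{gromov}.
\end{proof}

\subsection{End of the proof}

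By a box we mean the intersection of $\widehat X$ with a product of $2N$ open intervals which is relatively compact in $\DD^N$ and projects injectively to $\Pi$. We regard a box also as an open subset of $X$. We claim that for each box $W$ the map
$$\iota:H^*_c(W,\IC(E))\to H^*_c(W,\cL(E))$$
is bijective. It is injective because $\iota$ has a left inverse.

Let $u\in\Gamma_c(W,\cL(E))$ be closed, and extend it by zero to $\widehat M$. Choose numbers $t_l$ and $\epsilon>0$ such that, with the notation $K(t)=\widehat X\cap\bigcap_l\{x_l\leq t_l+t\}$,
$$\mathrm{supp}\,u\subset K(0),\qquad K\big((4^m+1)\epsilon\big)\Subset W.$$
Put $K=K(4^m\epsilon)$. Construct $R$ for this value of $\epsilon$, and let $T=1-R$.

We apply Lemma \ref{cut} on $\widehat M$, with $p=2n+1$. Its first assumption holds by (\ref{Rbound}). Its second assumption follows from the first, from Proposition \ref{identity}, and from Proposition \ref{gromov} for the bounded pluriharmonic weights $\sum\xi_lx_l$. We get $T^{2^m}u=dw$, that is,
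$$u=Ru'+dw,\qquad u'=\sum_{0\leq k<2^m}T^ku.$$
Here $u'$ is closed, and both $u'$ and $w$ are supported in $K$. It remains to see that the class of $Ru'$ is in the image of $\iota$.

By the K\"unneth formula, $[\Delta]$ defines an element of
$$H^*_c\big(W\times K,\IC(E)\boxtimes\IC(E^*)\big)=H^*_c(W,\IC(E))\otimes H^*(K,\IC(E^*)).$$
Its image in $H^*_c(W,\cL(E))\otimes H^*(K,\cL(E^*))$ is represented by $\sum a_i\otimes b_i|_K$. Note that $a_i$ has compact support in $W$ whenever $b_i|_K\neq0$. By (\ref{stokes}), the map $b\mapsto\int b\wedge u'$ defines a linear form on $H^*(K,\cL(E^*))$. Contracting with it gives the class of $Ru'$. This class therefore comes from $H^*_c(W,\IC(E))$, and the claim is proved.

Let $\mathcal G$ be the cone of $\iota$. We have shown that $H^*_c(W,\mathcal G)=0$ for every box $W$. The boxes contained in a given box $W_0$ form a basis of its topology, stable under finite intersections. By the Mayer--Vietoris sequence and a direct limit, $H^*_c(V,\mathcal G)=0$ for every open $V\subset W_0$. Comparing $V=W_0$ with $V=W_0\sm\{x\}$, we find that the stalk of $\mathcal G$ at any $x\in W_0$ is acyclic. So $\iota$ is an isomorphism. It is unique because the endomorphisms of $\IC(E)$ are those of $E$. This proves Theorem \ref{main}.\hfill$\square$

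\section{Proofs of the corollaries and final comments}

In this section $\omega_0$ is again the Fubini--Study form.

\begin{proof}[Proof of Corollary \ref{zucker}]
Both conditions of Definition \ref{adm} pass to smooth closed subvarieties. So it is enough to show that the Bergman metric $\omega$ of $S=\Gamma\backslash\Omega$ is admissible on the Baily--Borel compactification $S^*$. It is complete, and quasi-isometric to the Kobayashi metric. By Borel \cite{Bo}, $S$ is hyperbolically embedded in $S^*$. By Kiernan \cite{Ki}, this means that the Kobayashi metric dominates a Hermitian metric of $S^*$. This gives (a).

By \cite{BB}, $S^*$ is embedded in $\PP^N$ by automorphic forms $f_0,\ldots,f_N$ of a sufficiently divisible weight $k$. Let $B$ be the Bergman kernel of $\Omega$ on the diagonal. Then
$$\omega=\frac1k\,\omega_0+\ddb\phi,\qquad\phi=\log B-\frac1k\log\sum|f_i|^2,$$
and $\phi$ is a function on $S$ which does not depend on the coordinates chosen on $\Omega$.

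Let $x\in S^*$ come from a rational boundary component $F$. Realize $\Omega$ as a Siegel domain of the third kind, fibred over $F$. We use two facts from \cite[\S\S1, 8, 10]{BB}. First, the connected group of automorphisms which fix $F$ pointwise acts transitively on each fibre of $\Omega\to F$, with constant Jacobians in these coordinates. Secondly, $x$ has a neighbourhood $V$ such that $V\cap S$ is the image of an open set of $\Omega$ lying over a relatively compact part of $F$. On that open set the $f_i$, written in these coordinates, come from holomorphic functions on $V$ without common zero.

By the first fact, $d\log B$ is invariant under that group. So $|d\log B|_\omega$ is a continuous function on $F$, and it is bounded over $V$. By the second fact, $\log\sum|f_i|^2$ is smooth on $V$, so it has bounded gradient near $x$ by (a). Since $S^*$ is compact, (b) follows.
\end{proof}

Zucker's conjecture is the case where $M=S$ and $E$ comes from a representation of the algebraic group. Such a bundle, with its homogeneous metric, is a polarized complex variation of Hodge structure \cite{Z3}.

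\begin{proof}[Proof of Corollary \ref{saper}]
With $\phi=-\log(-\psi)$ we have
$$A\omega_0+\ddb\phi=A\omega_0+\frac{\ddb\psi}{-\psi}+i\partial\phi\wedge\db\phi\geq(A-A_0)\omega_0+i\partial\phi\wedge\db\phi.$$
So $\phi$ has bounded gradient. It is also proper, so the metric is complete, hence admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{neg}]
By Siu--Yau \cite{SY}, adding one point to each end of $M$ gives a compact complex space $X$. Let $x$ be one of these points. A Busemann function $r$ of the end is $C^2$, has $|dr|=1$, and $-\ddb r$ is comparable to $\omega$ (see \cite{SY} and \cite[\S3.2]{Y}). Approximating $r$ in the fine $C^2$ topology, we get a smooth function, still denoted by $r$, with bounded gradient and the same comparison. The coordinates of a local embedding of $(X,x)$ are bounded harmonic functions on the end. By the Cheng--Yau estimate \cite{CY} they have bounded gradient near $x$. So $\omega$ dominates an ambient metric there.

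An isolated singularity is algebraic \cite{Ar}. Thus $(X,x)$ is isomorphic to a germ of a projective variety $X_1$, which we may take smooth outside $x$. Let $\chi$ be a cut-off function equal to $1$ near $x$. For $A$ large, $A\omega_0-\ddb(\chi r)$ is an admissible metric on $X_1\sm\{x\}$, and it is quasi-isometric to $\omega$ near $x$. By Theorem \ref{main}, the $L^2$ complex of $\omega$ is the intersection complex near each added point, hence on $X$. The groups in the statement are the intersection cohomology groups of a space with isolated singularities.
\end{proof}

\noindent{\bf Remarks.}
\begin{enumerate}
\item The bound on $d\phi$ cannot be dropped. The Poincar\'e metric $\omega_P$ in the proof of Lemma \ref{eta} satisfies all the other conditions on $U$. Its $L^2$-cohomology is $H^*(\widetilde X)$ by \cite{Z1,CKS,KK}, and this is in general larger than $IH^*(X)$.
\item We needed a potential, rather than a bounded primitive, only in Lemma \ref{approx}. Suppose that (a) holds, that $\omega-A\omega_0$ is the differential of a bounded form, and that $\omega$ is bounded above by a Poincar\'e metric on some normal crossing compactification. Then the metrics $\omega_\nu=\omega+\eta/\nu$ can be used instead, and the conclusion of Theorem \ref{main} still holds.
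\item Projectivity of $X$ was used to construct the covering in Section 4.1. So we do not recover the results of \cite{CKS,KK,Mo2,Sa,SZ} in their full analytic generality. We also do not know whether every complete K\"ahler--Einstein metric of finite volume on a quasi-projective manifold is admissible for a suitable compactification.
\end{enumerate}

\end{document}
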